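# Commuting $p$-adic power series come from formal groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lubin predicted in 1994 that a noninvertible $p$-adic power series can commute with a nontorsion invertible one only if there is a formal group "in the background". We prove this over every finite extension of $\mathbf Q_p$, for every finite Weierstrass degree, with no assumption on multiplicities of roots. The two series are always obtained from endomorphisms of a formal group by dividing by a finite cyclic group of automorphisms. The same holds for two commuting noninvertible series with nonzero linear terms and no common iterate. When the roots are simple, the series are themselves endomorphisms of a formal group, which is Lubin's conjecture.

## 1. Introduction

Let $K/\mathbf Q_p$ be finite, with ring of integers $O$ and uniformizer $\pi$. Formal groups are one-dimensional and commutative. Roots are taken in the open unit disc.

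Lubin observed that "for an invertible series to commute with a noninvertible series, there must be a formal group somehow in the background" [Lu2, p. 341]. This has been made precise in two ways. Let $f,u\in XO[[X]]$ commute, with $0<|f'(0)|<1$ and $u$ invertible of infinite order.

* **Lubin's conjecture** ([Sa, p. 131], as quoted in [Sp]). If $f'(0)$ is a uniformizer and all iterates of $f$ have simple roots, then $f$ and $u$ are endomorphisms of a formal group over $O$.
* **The semi-conjugacy conjecture** (Berger [Be2, Introduction]). If $f\not\equiv0\bmod\pi$, then there are a formal group $G$, endomorphisms $f_G,u_G$ and a series $h\ne0$ with $f\circ h=h\circ f_G$ and $u\circ h=h\circ u_G$.

The best previous results are the following.

* Specter [Sp] proved Lubin's conjecture for $K=\mathbf Q_p$ when $f$ has Weierstrass degree $p$.
* Berger [Be1] treated "full" commuting families. In [Be2] he treated simple roots and any finite Weierstrass degree under two conditions. The first is that $e(K/\mathbf Q_p)\le p-1$, or (by a remark credited to Specter) that $f'(0)$ is a uniformizer. The second is that the linear coefficients of the series commuting with $f$ contain an open subgroup of the units of some subfield containing $f'(0)$. This covers $K=\mathbf Q_p$.
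* In the same paper, Berger reduced to simple roots the case where all nonzero roots of all iterates have the same multiplicity. That multiplicity is then prime to $p$.
* Debaisieux [De] treated arbitrary $K$, for simple roots and Weierstrass degree $p$, when $f'(0)$ is a uniformizer of $\mathbf Z_p$ and $u'(0)\in\mathbf Z_p^\times$. He records the remaining cases as open.

We prove both conjectures, in a stronger form.

**Theorem A.** *Let $f\in XO[[X]]$ satisfy $0<|f'(0)|<1$ and $f\not\equiv0\bmod\pi$. Suppose $f$ commutes with a nonzero $s_0\in XO[[X]]$ such that $s_0^{\circ b}\neq f^{\circ a}$ for all $b\ge1$, $a\geq0$. Then there are a formal group $G$ of finite height over $O$, an integer $w\ge1$, and $h\in Y^wO[[Y]]^\times$ with the following properties, where $O'$ is the ring of integers of a finite unramified extension of $K$.*

1. *$\operatorname{Aut}_{O'}(G)$ has a cyclic subgroup of order $w$ whose ring of invariants in $O'[[Y]]$ is $O'[[h]]$.*
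2. *For every $s\in XO[[X]]$ commuting with $f$, there is $s_G\in\operatorname{End}_{O'}(G)$ with $s\circ h=h\circ s_G$.*

**Theorem B.** *If moreover all iterates of $f$ have simple roots, there is a unique formal group $F$ over $O$ such that every $s\in XO[[X]]$ commuting with $f$ is an endomorphism of $F$.*

Any nontorsion invertible $u$ commuting with $f$ can serve as $s_0$. Theorem B assumes nothing about the height, the ramification of $K$, or the valuation of $f'(0)$. It proves Lubin's conjecture, apart from the easy case $f\equiv0\bmod\pi$, which is Remark 3.2.

Conversely, every endomorphism of a formal group descends to its quotient by a finite group of automorphisms. This is Lubin's source of examples [Lu2, p. 344], and Theorem A says that there are no others. Since $s_0$ may be noninvertible, it is an analogue for the $p$-adic disc of the Fatou–Julia–Ritt classification of commuting rational maps. The integer $w$ can be divisible by $p$: for $p=2$ and $f=4X+X^2$, one has $G=\widehat{\mathbf G}_m$ and $h=Y^2/(1+Y)$.

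**Plan.** Sections 2 and 3 prove Theorem B by elementary means. They build on Berger's device of dividing repeatedly by an iterate of $f$ [Be2, §2]. For Theorem A, we first construct a formal group at the boundary of the disc (§4) and show that it is constant (§5). In §6 we prove that almost all roots of the iterates have the same multiplicity $w$. For this we view two backward orbits as two untilts of one point in characteristic $p$. Section 7 constructs $h$.

## 2. Preliminaries

In §§2–3, $K$ is any complete discretely valued field of characteristic $0$ and residue characteristic $p$. We need this generality in §4.

Put $R=O[[X]]$. Let $C$ be a completed algebraic closure of $K$, let $D\subset C$ be the open unit disc, and let $D[r]$ be the closed disc of radius $r$. Write $|\cdot|_r$ for the Gauss norm at radius $r$, and $\|\cdot\|=|\cdot|_1$. A bar denotes reduction modulo $\pi$.

A nonzero analytic function on $D$ defined over $K$ lies in $R[1/p]$ if and only if it has finitely many zeros. For meromorphic $\psi$ we have $|\psi'|_r\le|\psi|_r/r$. Let $\deg_r\psi$ be the number of zeros minus the number of poles of $\psi$ in $D[r]$. It is the right derivative of $\log|\psi|_r$ with respect to $\log r$. Hence
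$$|\psi-\psi_1|_r<|\psi_1|_r\ \Longrightarrow\ \deg_r\psi=\deg_r\psi_1. \tag{2.1}$$

**Lemma 2.1.** *Let $U\in R$, and let $P\in XR$ have finite Weierstrass degree $N$.*

*(a) Let $A_0,\dots,A_{j-1}\in R$ and $A_j\in R[1/p]\setminus R$. If $U\equiv\sum_{i\le j}A_iP^i \bmod P^{j+1}$ in $C[[X-\alpha]]$ for every zero $\alpha$ of $P$, then $A_j$ has at least $N$ zeros.*

*(b) If $A\in K[[Y]]$ and $U=A(P)$ in $C[[X-\alpha]]$ for every zero $\alpha$ of $P$, then $A\in O[[Y]]$.*

*Proof.* (a) Choose $l>0$ with $\|\pi^lA_j\|=1$. By Weierstrass preparation, $\pi^l(U-\sum A_iP^i)=P^{j+1}Q$ with $Q\in R$. Reducing modulo $\pi$ shows that $\bar P$ divides $\overline{\pi^lA_j}$.

(b) By (a), the first nonintegral coefficient of $A$ would be a nonzero constant with a zero. ∎

Fix $f\in XR$ of finite Weierstrass degree $d$, with $\mu=f'(0)$ and $0<|\mu|<1$. Write $f_n=f^{\circ n}$. Choose $r_0<1$ in $|C^\times|$ larger than the absolute values of all zeros of $f$ and $f'$, and set $r_m=r_0^{1/d^m}$. Then $f^{-1}(D[r_m])=D[r_{m+1}]$ and $|\psi\circ f|_{r_{m+1}}=|\psi|_{r_m}$.

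Lubin's logarithm
$$L=\lim_n f_n/\mu^n=X\prod_{n\ge0}\frac{f_{n+1}}{\mu f_n}$$
converges on $D$ and satisfies $L\circ f=\mu L$. The series in $XK[[X]]$ commuting with $f$ are therefore the series $[t]=L^{-1}(tL)$, for $t\in K$.

The zero set $\Lambda$ of $L$ is the set of roots of the $f_n$. The multiplicity $e(\alpha)$ of $\alpha\in\Lambda$ in $L$ equals its multiplicity in any $f_n$ vanishing at $\alpha$. Since $\Lambda$ is infinite, $L$ is unbounded. Consequently a nonzero integral $[t]$ has finite Weierstrass degree, because otherwise $tL=L\circ[t]$ would be bounded.

From now on we assume:

> **(H)** $[t]\in R$ for some $t\ne0$ having no positive power in $\mu^{\mathbf Z}$, and $\mu,t$ are algebraic over $\mathbf Q_p$.

This holds in Theorem A, with $t=s_0'(0)$.

**Lemma 2.2.** *All zeros of $L'$ and of $f'$ lie in $\Lambda$.*

*Proof.* We have $(L'\circ f_n)f_n'=\mu^nL'$. Thus zeros of $f'$ are zeros of $L'$. Also, since orbits tend to $0$, the orbit of any zero of $L'$ meets a zero of $f'$. So the nonzero critical values of $L$ lie in finitely many cosets of $\mu^{\mathbf Z}$.

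The map $[t]$ is surjective on $D$, and $L\circ[t]=tL$. So the set of critical values is stable under division by $t$. By (H), there is no nonzero critical value. ∎

It follows that the postcritical set
$$\Sigma=\{f_n(z):f'(z)=0,\ n\ge1\}$$
is a finite subset of $\Lambda$. It also follows that $v=L/L'$ is analytic on $D$. (Up to a scalar, $v$ is Lubin's Lie logarithm.) Its zeros are the points of $\Lambda$, and
$$v'(\alpha)=1/e(\alpha)\quad(\alpha\in\Lambda),\qquad v\circ f=f'v .$$

Put $\gamma=\|f'\|$. For $r\geq r_0$ we have $|f'|_r=\gamma r^l$, where $l$ is the number of zeros of $f'$. Since $|v|_{r_m}=|f'|_{r_{m+1}}|v|_{r_{m+1}}$ and $\prod r_m>0$, we get
$$|v|_{r_m}\asymp\gamma^{-m}. \tag{2.2}$$
Here $\asymp$ means that the ratio lies between two positive constants. As $v$ has infinitely many zeros, it is unbounded. Hence $\gamma<1$.

**Lemma 2.3.** *Let $\tau\in K$ satisfy $|\tau||v|_r\le|p|^2r$. Then $[\exp\tau]$ converges on $D[r]$, and*
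$$[\exp\tau]-X=\tau v\,(1+\varepsilon),\qquad |\varepsilon|_r\le\frac{|\tau||v|_r}{|p|r},$$
*with $\varepsilon$ analytic on $D[r]$. Its derivative at $\alpha\in\Lambda\cap D[r]$ is $\exp(\tau/e(\alpha))$.*

*Proof.* On series converging on $D[r]$, the derivation $\nabla=v\,d/dX$ has norm at most $|v|_r/r$. So $\exp(\tau\nabla)$ is a continuous algebra automorphism. It sends $L$ to $\exp(\tau)L$, because $\nabla L=L$. Hence
$$[\exp\tau]=\sum_i\tau^i\nabla^iX/i!.$$
For $i\ge1$ we have $\nabla^iX=v\cdot(\nabla^{i-1}X)'$, with $|(\nabla^{i-1}X)'|_r\le(|v|_r/r)^{i-1}$ and $|i!|\ge|p|^{i-1}$. This gives the estimate. Finally, $(\nabla^iX)'(\alpha)=v'(\alpha)^i$. ∎

**Lemma 2.4.** *There is $\tau\in K^\times$, algebraic over $\mathbf Q_p$, with $|\tau||v|_{r_0}\le|p|^2r_0$ and $[\exp\tau]\in R$.*

*Proof.* Choose $b\ge1$ and $a\ge0$ with $|t^b|=|\mu^a|$. After multiplying $(a,b)$ by a positive integer, $t^b/\mu^a=\exp\tau$ with $\tau$ as small as required. By (H), $\tau\neq0$.

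By Lemma 2.3, the identity $[t^b]=[\exp\tau]\circ f_a$ holds between analytic functions on $D[r_a]$. This disc contains every zero of $f_a$, so Lemma 2.1(b) applies. ∎

Fix such a $\tau$. Put
$$U_n=[\exp(p^n\tau)]\in R,\qquad g_n=U_n-X.$$
Let $m(n)$ be the largest $m$ with $|p^n\tau||v|_{r_m}\le|p|^2r_0$. By (2.2),
$$|p^n|\asymp\gamma^{m(n)}. \tag{2.3}$$

**Lemma 2.5.** *There are $\kappa_1,\kappa_2>0$ such that the following hold for all $n$, with $m=m(n)$.*

*(a) The zeros of $g_n$ are simple and lie in $\Lambda$.*

*(b) $g_n$ vanishes on $\Lambda\cap D[r_m]$, and this set has at least $\kappa_1d^m$ elements.*

*(c) $|g_n|_{r_{m+M}}\ge\kappa_2^{1/M}$ whenever $\gamma^M<\kappa_2$.*

*Proof.* (a) If $U_n(\alpha)=\alpha$, then $L\circ U_n=\exp(p^n\tau)L$ gives $L(\alpha)=0$ and $U_n'(\alpha)^{e(\alpha)}=\exp(p^n\tau)\neq1$.

(b) The vanishing follows from Lemma 2.3. For the count, fix $\beta\in\Lambda\setminus\Sigma$, say in $D[r_l]$. For $m\ge l$ it has $d^{m-l}$ distinct preimages under $f_{m-l}$, all in $D[r_m]$.

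(c) By Lemma 2.3, (2.2) and (2.3), $|g_n|_{r_m}\ge\kappa_2$ for some constant $\kappa_2>0$. The identity $g_n\circ f=f(X+g_n)-f(X)$ gives
$$|g_n|_{r_i}\le|g_n|_{r_{i+1}}\max(\gamma,|g_n|_{r_{i+1}}).$$
Hence $\kappa_2\le\max(\gamma,|g_n|_{r_{m+M}})^M$. ∎

## 3. Simple roots

**Theorem 3.1.** *Assume (H), and that $e(\alpha)=1$ for all $\alpha\in\Lambda$. Then $F=L^{-1}(L(X)+L(Y))$ has coefficients in $O$.*

This implies Theorem B, since any formal group admitting $f$ as an endomorphism has logarithm $L$.

*Proof.* By Lemma 2.2, $L'$ has no zeros, so $L'\in R^\times$. Thus $\gamma=|\mu|$, and $\partial=(1/L')\,d/dX$ preserves $R$. For $c\in K$, Taylor's formula gives
$$F_c(X,Y):=L^{-1}(L(X)+cL(Y))=\sum_i\frac{c^iL(Y)^i}{i!}\,\partial^iX=\sum_jA_j(c)Y^j .$$
Each $A_j(c)$ is a polynomial in $c$ with coefficients in $R[1/p]$.

Put $c_n=(\exp(p^n\tau)-1)/\mu^{m(n)}$. These elements lie in one finite extension of $\mathbf Q_p$, and $|c_n|\asymp1$ by (2.3). Pass to a subsequence along which $c_n\to c\ne0$.

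*Step 1: $F_c$ is integral.* Let $P=f_{m(n)}$, and let $\alpha$ be a zero of $P$. By Lemma 2.5(b), $U_n(\alpha)=\alpha$. So $U_n$ and $\sum_jA_j(c_n)P^j$ both lie in $\alpha+(X-\alpha)C[[X-\alpha]]$. Composing either with $L$ gives $(1+c_n\mu^{m(n)})L$. As $L'(\alpha)\ne0$, the two series are equal.

Suppose that $j$ is minimal with $A_j(c)\notin R$. For large $n$ we have $A_i(c_n)-A_i(c)\in R$ for all $i\le j$. Then $A_j(c_n)$ has as many zeros as $A_j(c)$. By Lemma 2.1(a), this fixed finite number is at least $d^{m(n)}$, a contradiction.

*Step 2: removing $c$.* Now let $P=[c]=F_c(0,Y)$. It is integral, so it has finite Weierstrass degree. Let $\beta$ be a zero of $P$. Both $F_c(X,Y)$ and $F(X,P(Y))$ lie in the maximal ideal of $C[[X,Y-\beta]]$, and they have the same composite with $L$. So they are equal. Apply Lemma 2.1(b) to the coefficient of each power of $X$. ∎

**Remark 3.2.** Suppose instead that $\mu$ is a uniformizer and $f\equiv0\bmod\pi$. Then $f/(\mu X)\in R$, so the product defining $L$ lies in $R$. Hence $F$ is integral in this case too.

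## 4. A formal group at the boundary

We now prove Theorem A. Call the original field $K_0$, and replace $K$ by the completed maximal unramified extension of $K_0$. Its residue field is $k=\overline{\mathbf F}_p$.

Let $O_{\mathcal E}$ be the $\pi$-adic completion of $R[1/X]$. Its fraction field $\mathcal E$ is complete and discretely valued for $\|\cdot\|$, with residue field $k((X))$. Let
$$T:O_{\mathcal E}\to O_{\mathcal E}[[Z]],\qquad \psi\mapsto\psi(X+Z),$$
be the Taylor map. A nonzero $s\in XR$ commuting with $f$ defines an isometric endomorphism $s^*\psi=\psi\circ s$ of $\mathcal E$. Ring homomorphisms act on power series through their coefficients.

For a function $\psi$ with $\psi'\neq0$, put
$$\Delta\psi(Z)=\psi(X+Z)-\psi(X),\qquad \ell_\psi=\Delta\psi/\psi',\qquad\eta_\psi=\psi''/\psi'.$$
The coefficients of $\ell_\psi$ are universal polynomials over $\mathbf Q$ in $\eta_\psi$ and its derivatives. The chain rule gives
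$$\eta_m:=\eta_{f_m}=\sum_{i<m}f_i'\cdot(\eta_f\circ f_i). \tag{4.1}$$
Since $\|f_i'\|=\gamma^i$, the $\eta_m$ converge to some $\eta\in O_{\mathcal E}$. So $\ell_{f_m}$ converges coefficientwise to some $\ell\in Z+Z^2\mathcal E[[Z]]$. With $\ell'=d\ell/dZ$, we have
$$\ell'\in1+ZO_{\mathcal E}[[Z]],\qquad \ell''/\ell'=T\eta,\qquad (T\ell)(Y)=\frac{\ell(Z+Y)-\ell(Z)}{\ell'(Z)}, \tag{4.2}$$
because the corresponding statements hold for each $\ell_{f_m}$. For $s$ as above we also have
$$(s^*\ell)\circ\Delta s=s'\ell . \tag{4.3}$$
Indeed, $(s^*\ell_{f_m})\circ\Delta s=s'\ell_{f_m\circ s}$, and $\eta_{f_m\circ s}=\eta_{s\circ f_m}=\eta_m+f_m'\cdot(\eta_s\circ f_m)$ tends to $\eta$.

**Proposition 4.1.** *For every integer $a\ge1$, the series $\ell^{-1}(a\ell)$ has coefficients in $O_{\mathcal E}$.*

*Proof.* The coefficient of $Z^i$ in $\ell_\psi^{-1}(a\ell_\psi)$ is a universal polynomial $B_i(a,\eta_\psi)$ in $a$ and the derivatives of $\eta_\psi$ of order at most $i-2$. Put $b_i=B_i(a,\eta)$, and suppose $j$ is minimal with $\|b_j\|>1$. We will expand $U_n^{\circ a}-X$ in powers of $g_n$, and count the zeros of the remainder in two ways.

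*Fixed approximations.* There is $\varepsilon>0$ with the following property. For $r_0\le r\le1$ and $i\le j$,
$$|y|_r\le r_0^{-1},\quad |\tilde y-y|_r\le\varepsilon,\quad|\tilde a-a|_r\le\varepsilon\quad\Longrightarrow\quad|B_i(\tilde a,\tilde y)-B_i(a,y)|_r<1. \tag{4.4}$$
Choose $N$ with $\gamma^N\le\varepsilon r_0$, and put $b_i^\circ=B_i(a,\eta_N)\in\operatorname{Frac}R$. Then $\|b_i^\circ-b_i\|<1$ for $i\leq j$.

Fix a large integer $M$, with $\gamma^M<\kappa_2$ and $\|b_j\|\kappa_2^{j/M}>1$. Let $n\to\infty$, and put
$$m=m(n),\qquad q=m-M,\qquad r=r_{m+M}.$$
Then $f_q$ maps $D[r]$ onto the fixed disc $D[r_{2M}]$.

*Interpolation.* Let $S$ be the finite set $(\Lambda\cap D[r_{2M}])\setminus\Sigma$. For $\beta\in S$ choose a local coordinate $t_\beta\in C[[X-\beta]]$ with $t_\beta^{e(\beta)}=L$. For large $n$, Lemma 2.3 gives
$$t_\beta\circ U_n=\omega_\beta t_\beta,\qquad \omega_\beta=\exp(p^n\tau/e(\beta)).$$
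Put $a_\beta=1+\omega_\beta+\dots+\omega_\beta^{a-1}$. It tends to $a$.

Choose polynomials $Q,A_n\in C[X]$ of degree less than $2j\,\#S$ with
$$Q\equiv\eta_{t_\beta},\qquad A_n\equiv a_\beta\qquad\bmod(X-\beta)^{2j}\quad\text{for all }\beta\in S.$$
The polynomial $Q$ does not depend on $n$, and $A_n\to a$. Define meromorphic functions on $D$ by
$$\tilde\eta=\eta_q+f_q'\cdot(Q\circ f_q),\qquad \tilde b_i=B_i(A_n\circ f_q,\tilde\eta),\qquad \Xi=U_n^{\circ a}-X-\sum_{i=1}^j\tilde b_i\,g_n^i .$$

*First count.* By (4.1), $|\eta_q-\eta_N|_r\le\gamma^N/r_0\le\varepsilon$. Also $|f_q'\cdot(Q\circ f_q)|_r\to0$. So (4.4) gives $|\tilde b_i-b_i^\circ|_r<1$ for large $n$. Since $r\to1$, we have $|b_i^\circ|_r\to\|b_i^\circ\|$. By minimality of $j$ and Lemma 2.5(c),
$$|\Xi+b_j^\circ g_n^j|_r\le1+o(1),\qquad |b_j^\circ g_n^j|_r\ge\|b_j\|\kappa_2^{j/M}-o(1).$$
Thus $\Xi\neq0$ for large $n$, and (2.1) gives
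$$\deg_r\Xi=j\deg_rg_n+O(1). \tag{4.5}$$

*Second count.* Let $\alpha\in D[r]$ be a zero of $g_n$ such that $\beta=f_q(\alpha)\notin\Sigma$. Then $\beta\in S$, and $t=t_\beta\circ f_q$ is a local coordinate at $\alpha$ with $t\circ U_n=\omega_\beta t$. Hence $\Delta t(U_n^{\circ a}-X)=a_\beta\,\Delta t(g_n)$. That is,
$$U_n^{\circ a}-X=\sum_{i\ge1}B_i(a_\beta,\eta_t)\,g_n^i\quad\text{in }C[[X-\alpha]].$$
By construction, $\tilde\eta\equiv\eta_t$ and $A_n\circ f_q\equiv a_\beta$ modulo $(X-\alpha)^{2j}$. So $\Xi$ vanishes to order at least $j+1$ at $\alpha$.

The zeros of $g_n$ are simple, and at most $\#\Sigma\cdot d^q$ of them have been excluded. The poles of $\Xi$ are cleared by a power of $f_q'$ depending only on $j$, and $f_q'$ has $O(d^q)$ zeros. Therefore
$$\deg_r\Xi\ge(j+1)\deg_rg_n-\kappa_3d^{q},$$
where $\kappa_3$ depends only on $f$ and $j$.

Comparing with (4.5) and using Lemma 2.5(b), we obtain
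$$\kappa_1d^m\le\deg_rg_n\le\kappa_3d^{m-M}+O(1).$$
This is impossible if $M$ was chosen with $\kappa_3d^{-M}<\kappa_1$. ∎

**Corollary 4.2.** *The series $\mathcal F(Z_1,Z_2)=\ell^{-1}(\ell(Z_1)+\ell(Z_2))$ is a formal group of finite height over $O_{\mathcal E}$.*

*Proof.* By (4.2), $\ell$ converges on the open unit disc over $\mathcal E$ and has only simple zeros. Let $P=\ell^{-1}(p\ell)$, which is integral.

If $P\equiv0\bmod\pi$, then $\ell=p^{-1}\ell\circ P$ has bounded coefficients. Since $\Delta f\not\equiv0\bmod\pi$, taking Gauss norms in (4.3) with $s=f$ would give $\gamma=1$. Hence $P$ has finite Weierstrass degree.

The logarithm of $P$ is $\ell$, and (H) holds with $t=1+p$. Apply Theorem 3.1 over $\mathcal E$. ∎

## 5. The formal group is constant

Let $\mathcal A$ be the ring of integers of the completed maximal unramified extension of $\mathcal E$. Its residue field is $k((X))^{\rm sep}$. The Taylor map extends uniquely to $T:\mathcal A\to\mathcal A[[Z]]$ with $T\equiv\mathrm{id}\bmod Z$. So does $d/dX$, and $Tb=\sum b^{(i)}Z^i/i!$. We also choose an extension of each $s^*$ to $\mathcal A$, and write $\Phi=f^*$.

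We first note that
$$\{b\in\mathcal A:b'=0\}=O. \tag{5.1}$$
Indeed, suppose $Tb=b$. Then $\bar b$ has zero derivative, so it is a $p$-th power, and its $p$-th root is again fixed by $T$. Thus $\bar b\in\bigcap_n(k((X))^{\rm sep})^{p^n}=k$. Subtract a constant, divide by $\pi$, and repeat. In particular, $K$ is algebraically closed in $\mathcal A[1/p]$.

We use three classical facts.

* Over a separably closed field of characteristic $p$, formal groups of equal finite height are isomorphic [La].
* A formal group of finite height $n$ over $\mathbf F_p$ has a universal deformation $\Gamma$ over $\mathbf Z_p[[t_1,\dots,t_{n-1}]]$. This means the following. Over a complete noetherian local ring with any residue field of characteristic $p$, each deformation is isomorphic, by an isomorphism reducing to the identity, to $\Gamma(\mathbf a)$ for a unique tuple $\mathbf a$ in the maximal ideal [LT].
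* The endomorphism ring of a formal group of finite height over a complete discrete valuation ring of mixed characteristic is finite over $\mathbf Z_p$. It embeds in the base ring by taking the linear coefficient [Lu1].

**Proposition 5.1.** *There are a formal group $G$ of finite height over $O$ and an isomorphism $\varphi:G\to\mathcal F$ over $\mathcal A$.*

*Proof.* By the first two facts, $\mathcal F\cong\Gamma(\mathbf a)$ for a tuple $\mathbf a$ in $\pi\mathcal A$. By (4.2), the series $\mathcal F(Z,Y)-Z$ in the variable $Y$ is an isomorphism $\mathcal F\to T\mathcal F$ over $\mathcal A[[Z]]$. It is the identity modulo $Z$.

We obtain an isomorphism $\Gamma(\mathbf a)\to\Gamma(T\mathbf a)$ that is the identity modulo $Z$. By uniqueness, $T\mathbf a=\mathbf a$. By (5.1), $G=\Gamma(\mathbf a)$ is defined over $O$. ∎

Every endomorphism of $G$ over $\mathcal A$ is defined over $O$, since its linear coefficient is algebraic over $\mathbf Q_p$. Put $E=\operatorname{End}(G)[1/p]\subset K$, a finite extension of $\mathbf Q_p$.

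Put $\nu=\varphi'(0)\in\mathcal A^\times$, so that $\ell\circ\varphi=\nu\log_G$. By (4.3), $\Delta s$ is a homomorphism $\mathcal F\to s^*\mathcal F$. Hence there is $c_s\in\operatorname{End}(G)$ with
$$\Delta s\circ\varphi=(s^*\varphi)\circ[c_s]_G,\qquad s'\nu=c_s\,s^*\nu . \tag{5.2}$$
Write $c=c_f$. Then $|c|=\gamma$.

Finally, let $\partial=\nu\,d/dX$. We claim that
$$X+\varphi(Y)=\sum_{i\ge0}\frac{\log_G(Y)^i}{i!}\,\partial^iX. \tag{5.3}$$
By (4.1) and (5.2), both $\eta$ and $-\nu'/\nu$ solve $y=\eta_f+f'\Phi(y)$. This equation has only one solution, because $\gamma<1$. So (4.2) gives $\ell'=\nu/T\nu$. Therefore $\ell^{-1}(\nu t)$ solves $dZ/dt=(T\nu)(Z)$ with $Z(0)=0$. So does $\exp(t\partial)X-X$. Substituting $t=\log_GY$ proves (5.3).

## 6. Almost all multiplicities are equal

**Theorem 6.1.** *If $\alpha_1,\alpha_2\in\Lambda\setminus(\Sigma\cup\{0\})$, then $e(\alpha_1)=e(\alpha_2)$.*

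Here is the idea. We map a disc in characteristic $p$ to $D\times D$, passing through $(\alpha_1,\alpha_2)$. The tangent cones of this map are rescalings of one $\mathbf Q_p$-subspace $V\subset C^2$, and the vector field $(\tau v,\tau v)$ lies in them. Differentiating at $(\alpha_1,\alpha_2)$ shows that $V$ is stable under multiplication by $(\tau/e(\alpha_1),\tau/e(\alpha_2))$. This turns out to be possible only when the multiplicities agree.

### 6.1. Canonical lifts

The constructions in this subsection are standard; compare [KR, Lemma 1.2], [Sp] and [FF, Ch. 4].

Let $\Omega\supset k$ be a complete, algebraically closed, nontrivially valued field. Put
$$A(\Omega)=O\otimes_{W(k)}W(O_\Omega)\ \subset\ W_O(\Omega)=O\otimes_{W(k)}W(\Omega).$$
Elements have unique Teichmüller expansions $\sum\pi^i\{b_i\}$. The ring $A(\Omega)$ is complete for the weak topology, which is that of convergence of each $b_i$. Elements with reduction in $\mathfrak m_\Omega$ are topologically nilpotent.

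Let $P$ be $f$ or $[c]_G$. Then $\bar P=a(X^q)$, with $a$ invertible and $q>1$ a power of $p$. For $f$, this is Lubin's theorem on series of finite Weierstrass degree commuting with a nontorsion invertible series [Lu2, Theorem 6.3 and Corollary 6.2.1]. It applies by Lemma 2.4 over $K_0$.

So $\bar P$ is a bijection of $\mathfrak m_\Omega$, and $|\bar P(x)-\bar P(y)|=|x-y|^q$. For $x\in\mathfrak m_\Omega$ and $n\in\mathbf Z$, put $x_n=\bar P^{\circ-n}(x)$. Since $P(X+Z)-P(X)\in(\pi Z,Z^2)$, there are unique lifts $\hat x_n\in A(\Omega)$ of the $x_n$ with $P(\hat x_{n+1})=\hat x_n$. They are
$$\hat x_n=\lim_iP^{\circ i}(\{x_{n+i}\}).$$
They are continuous in $x$ and compatible with continuous $k$-embeddings of fields. **We use $P=f$ for the letters $x,y,\xi$, and $P=[c]_G$ for the letter $z$.**

Let $C^\flat$ be the tilt of $C$, and let $\theta:A(C^\flat)\to O_C$ be Fontaine's surjection, $\theta\{b\}=b^\sharp$. The weak topology is the $(\pi,\ker\theta)$-adic topology. So the same contraction argument shows that every backward $P$-orbit in $D$ is $(\theta\hat x_n)_n$ for a unique $x\in\mathfrak m_{C^\flat}$.

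Let $\tilde G(\Omega)$ be $\mathfrak m_\Omega$ with the group law $\bar G$. It is a Hausdorff topological $E$-vector space. By uniqueness of lifts, the continuous map
$$\lambda_G:\tilde G(C^\flat)\to C,\qquad z\mapsto\log_G\theta(\hat z_0)$$
is $E$-linear. Its kernel is the rational Tate module of $G$, which is finite-dimensional over $\mathbf Q_p$.

The map $\lambda_G$ is also open. Indeed, if $|b|\le|p|^2$, a backward orbit of $\exp_G(b)$ gives $z$ with $\lambda_G(z)=b$ and $|z^\sharp|\le|\pi|$. For such $z$, the elements $[p^n]_G(z)$ tend to $0$ uniformly.

### 6.2. Two untilts

From now on $\Omega$ is the completed algebraic closure of $k((X))$. Write $A=A(\Omega)$, and let $\xi\in\mathfrak m_\Omega$ be the class of $X$.

The reduction of $\Phi$ extends by continuity to $\Omega$, with $|\Phi b|=|b|^d$. It is an automorphism, because $k((X))$ is finite over $k((\bar f))$. The map $X\mapsto\hat\xi_0$ extends uniquely to an embedding $\mathcal A\subset W_O(\Omega)$ lifting $k((X))^{\rm sep}\subset\Omega$. By uniqueness of lifts, this embedding is $\Phi$-equivariant and $\Phi^{-n}X=\hat\xi_n$.

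We have
$$\nu\in A. \tag{6.1}$$
To see this, put $N_i(b)=\max_{l\le i}|b_l|$. Multiplication by an element of $A$ does not increase $N_i$. Since $\Phi\nu=(f'/c)\nu$ and $f'/c\in R\subset A$, we get $N_i(\nu)^d\le N_i(\nu)$. So $N_i(\nu)\le1$ for all $i$.

For $i=1,2$, choose a backward $f$-orbit of $\alpha_i$. It corresponds to a nonzero element of $\mathfrak m_{C^\flat}$. Choose a continuous $k$-embedding $\iota_i:\Omega\to C^\flat$ sending $\xi$ to that element. Define
$$\Theta=(\theta\iota_1,\theta\iota_2):A\to O_C^2,\qquad \lambda=(\lambda_1,\lambda_2)=(\lambda_G\iota_1,\lambda_G\iota_2):\tilde G(\Omega)\to C^2 .$$
Thus $\Theta(\hat\xi_0)=(\alpha_1,\alpha_2)$. Operations on $C^2$ are coordinatewise, and we use the maximum norm. Let $V\subset C^2$ be the closure of the image of $\lambda$. It is an $E$-subspace.

**Lemma 6.2.** *There is no $b\in C^\times$ with $(0,b)\cdot V\subset V$.*

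*Proof.* We first show that $(0,b')\in V$ implies $b'\in\lambda_2(\ker\lambda_1)$. Suppose $\lambda(z^{(n)})\to(0,b')$. Let $N=\ker\lambda_G$, and let $B=\iota_1\tilde G(\Omega)$, a closed subspace of $\tilde G(C^\flat)$. Write $N=(N\cap B)\oplus N'$. Since $\lambda_G$ is open, we can write, in $\tilde G(C^\flat)$,
$$\iota_1z^{(n)}=t_n+t_n'+\varepsilon_n,\qquad t_n\in N\cap B,\quad t_n'\in N',\quad\varepsilon_n\to0.$$

The finite-dimensional space $N'$ injects into the Hausdorff quotient $\tilde G(C^\flat)/B$. Hence $t_n'\to0$, and so $z^{(n)}-\iota_1^{-1}t_n\to0$. Thus $b'$ is a limit of elements of $\lambda_2(\ker\lambda_1)$. This space is finite-dimensional, hence closed, so it contains $b'$.

If $(0,b)V\subset V$ with $b\neq0$, it follows that $\lambda_2$ has finite-dimensional image. Its kernel is also finite-dimensional. Then $\tilde G(\Omega)=\mathfrak m_\Omega$ would be locally compact, which it is not. ∎

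### 6.3. Tangent cones

Let $j:\Omega\to\Omega$ be an isometric $k$-embedding. Put
$$x=j\xi,\qquad a_m=\Theta(\hat x_m),\qquad\rho_m=\Theta(j\Phi^{-m}\nu).$$
Reducing modulo $\pi$ shows that the absolute values of the coordinates of $a_m$ and $\rho_m$ tend to $1$. By (5.2),
$$c^m\rho_0=f_m'(a_m)\,\rho_m . \tag{6.2}$$
Call $j$ *good* if $\rho_0\in(C^\times)^2$. The identity is good, by (6.2) and because $\alpha_1,\alpha_2\notin\Sigma$.

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbf N$. Call a sequence in $\mathfrak m_\Omega$ *small* if the supremum of its absolute values is less than $1$.

**Lemma 6.3.** *Let $j$ be good. For a small sequence $(\varepsilon^{(m)})$, put $y^{(m)}=\bar f^{\circ m}(x_m+\varepsilon^{(m)})$. Then there is a small sequence $(z^{(m)})$ with*
$$\lim_{\mathcal U}\left(\frac{\Theta(\hat y^{(m)}_0)-a_0}{c^m\rho_0}-\lambda(z^{(m)})\right)=0. \tag{6.3}$$
*Conversely, for every small $(z^{(m)})$ there is a small $(\varepsilon^{(m)})$ satisfying (6.3).*

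*Proof.* Let $\Omega^*$ be the ring of bounded sequences in $\Omega$, modulo those tending to $0$ along $\mathcal U$. Define $C^*$ likewise. Both are complete algebraically closed valued fields. Write $\langle b_m\rangle$ for the class of a sequence. The classes of small sequences form $\mathfrak m_{\Omega^*}$. We use three $O$-algebra homomorphisms.

* The map $\prod_mO_\Omega\to O_{\Omega^*}$ induces $\prod_mA\to A(\Omega^*)$, also written $\langle\ \rangle$.
* For $b\in\Omega^\times$ we have $|j\Phi^{-m}b|\to1$. So $b\mapsto\langle j\Phi^{-m}b\rangle$ maps the whole field $\Omega$ into $O_{\Omega^*}$. It induces $J:W_O(\Omega)\to A(\Omega^*)$.
* The maps $\langle b_m\rangle\mapsto\langle(\iota_ib_m)^\sharp\rangle$ from $O_{\Omega^*}$ to $O_{C^*}$ are multiplicative, and additive modulo $p$. They induce a continuous map $\Theta:A(\Omega^*)\to O_{C^*}^2$. For sequences in $A$ it satisfies $\Theta\langle b_m\rangle=\langle\Theta b_m\rangle$.

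For $n\in\mathbf Z$, put
$$Z_n=\langle\hat y^{(m)}_{m+n}-\hat x_{m+n}\rangle\in A(\Omega^*),\qquad\varphi_n=J\Phi^{-n}\varphi\in YA(\Omega^*)[[Y]].$$
The series $\varphi_n$ is invertible under composition. The reduction of $Z_n$ lies in $\mathfrak m_{\Omega^*}$, since $|y^{(m)}_{m+n}-x_{m+n}|=|\varepsilon^{(m)}|^{1/d^n}$. Taylor's formula and (5.2) give
$$Z_{n-1}=(J\Phi^{-n}\Delta f)(Z_n),\qquad(J\Phi^{-n}\Delta f)\circ\varphi_n=\varphi_{n-1}\circ[c]_G .$$
So the elements $\varphi_n^{-1}(Z_n)$ form a backward $[c]_G$-orbit.

Choose a small sequence $(z^{(m)})$ with $\bar\varphi_0\langle z^{(m)}\rangle=\langle\varepsilon^{(m)}\rangle$. As $\bar\varphi_0$ is a bijection of $\mathfrak m_{\Omega^*}$, we may equally start from $(z^{(m)})$ and choose $(\varepsilon^{(m)})$. By uniqueness of lifts,
$$Z_n=\varphi_n\langle\hat z_n^{(m)}\rangle .$$

It remains to prove (6.3). Put $\delta_{m,i}=\Theta(\hat y_i^{(m)})-a_i$ and $\zeta=\langle\Theta\hat z_0^{(m)}\rangle$. For $n\ge0$, the last identity gives
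$$\langle\delta_{m,m-n}\rangle=(\Theta\varphi_{-n})\big([c^n]_G(\zeta)\big).$$
The series $\Theta\varphi_{-n}$ is integral, with unit linear coefficient $\langle\rho_{m-n}\rangle$. Moreover $c^{-n}[c^n]_G(\zeta)\to\log_G\zeta$. Hence, as $n\to\infty$,
$$\langle\delta_{m,m-n}\rangle\to0,\qquad\Big\langle\frac{\delta_{m,m-n}}{c^n\rho_{m-n}}\Big\rangle\to\log_G\zeta=\langle\lambda(z^{(m)})\rangle. \tag{6.4}$$

The coordinates of $f'(a_i)$, for $i\ge1$, are nonzero by (6.2), and their absolute values tend to $\gamma$. Let $b>0$ be a lower bound for these absolute values. Since $\delta_{m,i-1}=f(a_i+\delta_{m,i})-f(a_i)$, we have $|\delta_{m,i-1}|\le|\delta_{m,i}|$ and
$$\delta_{m,i-1}=f'(a_i)\,\delta_{m,i}\,(1+\epsilon),\qquad|\epsilon|\le|\delta_{m,i}|/b.$$
When $|\delta_{m,m-n}|<b$, we multiply these relations for $1\le i\le m-n$ and use (6.2). This gives
$$\frac{\delta_{m,0}}{c^m\rho_0}=\frac{\delta_{m,m-n}}{c^n\rho_{m-n}}\,(1+\epsilon'),\qquad|\epsilon'|\le|\delta_{m,m-n}|/b .$$
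Pass to classes in $(C^*)^2$ and let $n\to\infty$. By (6.4), we obtain (6.3). ∎

**Lemma 6.4.** *For every good $j$, we have $\tau v(a_0)/\rho_0\in V$.*

*Proof.* For each $m$, let $n$ be minimal with $m(n)\ge m$. By (2.3), $|p^n|\asymp|c|^m$. Put $\varepsilon^{(m)}=\bar g_n(x_m)$. By Lemma 2.5(b),
$$|\varepsilon^{(m)}|\le|x_m|^{\kappa_1d^m}=|x|^{\kappa_1},$$
so this sequence is small.

Since $U_n$ commutes with $f$, we have $y^{(m)}=\bar U_n(x)$ and $\hat y^{(m)}_0=U_n(\hat x_0)$. By Lemma 6.3, the distance from $g_n(a_0)/(c^m\rho_0)$ to $V$ tends to $0$ along $\mathcal U$. This remains true after multiplying by the bounded scalars $c^m/p^n\in E$. Finally, $g_n(a_0)/p^n\to\tau v(a_0)$ by Lemma 2.3. ∎

### 6.4. Proof of Theorem 6.1

Take $j=\mathrm{id}$, so that $a_0=(\alpha_1,\alpha_2)$ and $\rho_0=\Theta\nu$. Let $z\in\tilde G(\Omega)$. Apply Lemma 6.3 to the constant sequence $z$. We obtain points $y^{(m)}$ with $|y^{(m)}-\xi|=|\varepsilon^{(m)}|^{d^m}\to0$ and
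$$\Theta(\hat y_0^{(m)})=a_0+c^m\rho_0\big(\lambda(z)+o(1)\big)\quad\text{along }\mathcal U. \tag{6.5}$$

For large $m$ there are isometric $k$-embeddings $j_m:\Omega\to\Omega$ such that $j_m\xi=y^{(m)}$ and $j_m\nu\to\nu$. Indeed, the substitutions $X\mapsto y^{(m)}$ on $k((X))$ are isometric for large $m$, and converge pointwise to the inclusion. By continuity of roots, they extend to any given finite separable extension so as still to converge pointwise to the inclusion. The Teichmüller coordinates of $\nu$ lie in the closure of a countable subset of $k((X))^{\rm sep}$. A diagonal argument, followed by arbitrary extension to $\Omega$, gives the $j_m$.

Thus $\Theta(j_m\nu)\to\rho_0$, and $j_m$ is good for large $m$. Apply Lemma 6.4 to $j_m$ and divide by $c^m\in E$:
$$\frac{\tau\,v\big(\Theta(\hat y_0^{(m)})\big)}{c^m\,\Theta(j_m\nu)}\in V.$$
Now $v(\alpha_i)=0$ and $v'(\alpha_i)=1/e_i$, where $e_i=e(\alpha_i)$. By (6.5), the limit along $\mathcal U$ is $(\tau/e_1,\tau/e_2)\cdot\lambda(z)$. So $V$ is stable under multiplication by $(\tau/e_1,\tau/e_2)$.

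Let $Q$ be the minimal polynomial of $\tau/e_1$ over $\mathbf Q_p$. Then $V$ is stable under $(0,Q(\tau/e_2))$, so $Q(\tau/e_2)=0$ by Lemma 6.2. The conjugate elements $\tau/e_1$ and $\tau/e_2$ have the same norm from $\mathbf Q_p(\tau)$ to $\mathbf Q_p$. Hence the positive rational number $e_1/e_2$ is a root of unity, and $e_1=e_2$. ∎

## 7. Proof of Theorem A

Let $w$ be the common multiplicity given by Theorem 6.1. Every $\alpha\in\Lambda$ has an iterated preimage outside the finite set $\Sigma\cup\{0\}$, and $e(f(\beta))$ divides $e(\beta)$ for $\beta\in\Lambda$. So $e(\alpha)$ divides $w$ for all $\alpha\in\Lambda$.

**Step 1: computing $\nu^w$.** The function $H_0=L^{w-1}/(L')^w$ has order $w-e(\alpha)$ at $\alpha\in\Lambda$, and has no other zeros or poles. So it is analytic with finitely many zeros, and $H_0\in R[1/p]$. For nonzero $s\in XR$ commuting with $f$,
$$s^*H_0=(s')^wH_0/s'(0).$$

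By (5.2), the element $q=\nu^w/H_0$ satisfies $\Phi q=(\mu/c^w)q$. Hence $q'/q=f'\,\Phi(q'/q)$, which forces $q'=0$ because $\gamma<1$. By (5.1), there is $\kappa\in K^\times$ with
$$H:=\nu^w=w^w\kappa\,L^{w-1}/(L')^w. \tag{7.1}$$
So $H\in R$, $\|H\|=1$, and $H$ vanishes to order $w-1$ at $0$. Comparing with (5.2) again gives
$$c_s^w=s'(0). \tag{7.2}$$

**Step 2: the automorphisms.** The Galois group of $k((X))^{\rm sep}/k((X))$ acts on $\mathcal A$ with fixed ring $O_{\mathcal E}$. It fixes $\mathcal F$. So it acts by
$$\sigma\varphi=\varphi\circ[\chi(\sigma)]_G,\qquad\sigma\nu=\chi(\sigma)\nu,$$
for a character $\chi$ with values in $\operatorname{Aut}(G)\subset O^\times$.

By (7.1), the order $w'$ of $\chi$ divides $w$. By (6.1), $\nu^{w'}\in O_{\mathcal E}\cap A$. This intersection is $R$, by successive approximation from $k((X))\cap O_\Omega=k[[X]]$. Thus $H$ is a $(w/w')$-th power in $R$. It vanishes to order $w-1$ at $0$, so $w'=w$.

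Therefore $\operatorname{Aut}(G)$ contains the group $\boldsymbol\mu_w$ of all $w$-th roots of unity. Moreover $M=(\operatorname{Frac}R)(\nu)$ is cyclic of degree $w$ over $\operatorname{Frac}R$, and its automorphisms are induced by automorphisms of $\mathcal A$.

**Step 3: integrality of $h$.** Define
$$h(Y)=L^{-1}\big(\kappa\log_G(Y)^w\big)\in K[[Y]].$$

For every $\alpha\in D$ there are $t_0\in C$ and a nonconstant $x_\alpha\in\alpha+tC[[t]]$ with
$$L(x_\alpha(t))=\kappa(t_0+t)^w.$$
If $\alpha\notin\Lambda$, this holds because $L'(\alpha)\ne0$. If $\alpha\in\Lambda$, it holds with $t_0=0$ because $e(\alpha)$ divides $w$. Differentiating gives $(x_\alpha')^w=H(x_\alpha)$. So $X\mapsto x_\alpha$, $\nu\mapsto x_\alpha'$ defines an embedding $M\to C((t))$. It carries $\partial$ to $d/dt$, and hence maps each $\partial^iX$ into $C[[t]]$.

Each $\partial^iX$ is an eigenvector for the Galois group of $M$, so $(\partial^iX)^w\in\operatorname{Frac}R$. We have just seen that this function has no poles in $D$. Hence $\partial^iX$ is integral over $R[1/p]$.

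By (5.3), each coefficient $\Psi_j$ of $X+\varphi(Y)$ lies in $M$ and is integral over $R[1/p]$. All its conjugates lie in $\mathcal A$. So its characteristic polynomial has coefficients in $R[1/p]\cap\mathcal A=R$.

Apply the embedding for $\alpha=0$, where $x_0(t)=L^{-1}(\kappa t^w)$, and set $t=0$. By (5.3), this sends $\sum\Psi_jY^j$ to $x_0(\log_GY)=h(Y)$. The coefficients of $h$ are therefore integral over $O$, so $h\in O[[Y]]$.

By (7.2) and the definition of $h$,
$$s\circ h=h\circ[c_s]_G,\qquad h\circ[\zeta]_G=h\quad(\zeta\in\boldsymbol\mu_w).$$

**Step 4: $h$ is the quotient map.** Since $L\circ h=\kappa\log_G^w$ is unbounded, $h\not\equiv0\bmod\pi$. The identity $(h')^w=(H\circ h)(\log_G')^w$ then gives $\|h'\|=1$.

Suppose $h(y)=0$ with $y\in D$. Then $\log_Gy=0$. The series $h(G(Y,y))$ and $h(Y)$ both vanish at $Y=0$ and have the same composite with $L$, so they are equal. Now $G(Y,y)-Y$ is $y$ times a unit of $O_C[[Y]]$. Taylor's formula gives $|y|\,\|h'\|\le|y|^2$, and so $y=0$.

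Hence $h\in Y^wO[[Y]]^\times$, and $O[[Y]]$ is free of rank $w$ over the normal ring $O[[h]]$. The group $\boldsymbol\mu_w$ acts faithfully and fixes $h$. So $O[[h]]$ is its ring of invariants.

**Step 5: descent to $K_0$.** Let $\sigma$ be the Frobenius of $K/K_0$. Let it act on the coefficients of $O_{\mathcal E}$, and extend it to $\mathcal A$. It fixes $\mathcal F$, so $b=(\varphi^\sigma)^{-1}\circ\varphi$ is an isomorphism $G\to G^\sigma$. By (7.1),
$$b'(0)^w=(\nu/\nu^\sigma)^w=\kappa/\kappa^\sigma.$$
Thus $b'(0)\in K$, the series $b$ is defined over $O$, and $h^\sigma\circ b=h$.

There is an invertible $\beta\in YO[[Y]]$ with $\beta^\sigma=b\circ\beta$. To construct it, solve for one coefficient at a time, using that $x\mapsto\sigma(x)/x$ is surjective on $O^\times$ and $\sigma-1$ is surjective on $O$.

Replace $G$ by $\beta^{-1}(G(\beta(Y_1),\beta(Y_2)))$ and $h$ by $h\circ\beta$. Both are now fixed by $\sigma$, so they are defined over the ring of integers of $K_0$. All endomorphisms of $G$ are defined over $EK_0\subset K$, which is a finite unramified extension of $K_0$. The last argument of Step 4 applies over its ring of integers $O'$. This proves Theorem A. ∎

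## References

[Be1] L. Berger, *Lubin's conjecture for full $p$-adic dynamical systems*, Publ. Math. Besançon (2016), 19–24.

[Be2] L. Berger, *Nonarchimedean dynamical systems and formal groups*, Proc. Amer. Math. Soc. 147 (2019), 1413–1419.

[De] M. Debaisieux, *Lubin's conjecture for height-one $p$-adic dynamical systems*, arXiv:2607.03257 (2026). See also arXiv:2603.03873.

[FF] L. Fargues and J.-M. Fontaine, *Courbes et fibrés vectoriels en théorie de Hodge $p$-adique*, Astérisque 406 (2018).

[KR] M. Kisin and W. Ren, *Galois representations and Lubin–Tate groups*, Doc. Math. 14 (2009), 441–461.

[La] M. Lazard, *Sur les groupes de Lie formels à un paramètre*, Bull. Soc. Math. France 83 (1955), 251–274.

[Lu1] J. Lubin, *One-parameter formal Lie groups over $\mathfrak p$-adic integer rings*, Ann. of Math. 80 (1964), 464–484.

[Lu2] J. Lubin, *Nonarchimedean dynamical systems*, Compositio Math. 94 (1994), 321–346.

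[LT] J. Lubin and J. Tate, *Formal moduli for one-parameter formal Lie groups*, Bull. Soc. Math. France 94 (1966), 49–59.

[Sa] G. Sarkis, *On lifting commutative dynamical systems*, J. Algebra 293 (2005), 130–154.

[Sp] J. Specter, *The crystalline period of a height one $p$-adic dynamical system*, Trans. Amer. Math. Soc. 370 (2018), 3591–3608; arXiv:1501.04611.
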